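\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb,times,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\B{\mathbb{B}}
\newcommand\D{\mathbb{D}}
\newcommand\PP{\mathbb{P}}
\newcommand\Ocal{\mathcal{O}}
\newcommand\Tcal{\mathcal{T}}
\newcommand\hra{\hookrightarrow}

\begin{document}

\title[Runge tubes in codimension one]{Runge tubes in codimension one\\ and automorphisms of $(\C^*)^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Forstneri\v c and Wold proved that an algebraic submanifold of codimension at least two in $\C^n$ is the zero section of a Runge embedding of its normal bundle, and they asked whether this holds for the hyperbola $H=\{zw=1\}\subset\C^2$. We show that it does not. We also show that a smooth connected plane algebraic curve which is not isomorphic to $\C^*$ has such a Runge tube if and only if it is isomorphic to $\C$. On the other hand, we construct Runge tubes around a class of hypersurfaces containing $H\times\C$. The main tool is a Schwarz lemma for Runge embeddings, proved by means of special Lagrangian tori. It implies that every holomorphic automorphism of $(\C^*)^2$ preserves the Haar form up to sign, so $(\C^*)^2$ does not have the density property.
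\end{abstract}

\keywords{Runge tube, holomorphic automorphism, density property, special Lagrangian torus, pseudoholomorphic curve}
\subjclass[2020]{32E30, 32M17, 32H02, 32Q65, 14R10}

\maketitle

\section{Introduction}

The first Runge domain in $\C^2$ biholomorphic to $\C^*\times\C$ was found by F.\ Bracci, J.\ Raissy and B.\ Stens\o nes \cite{BRS}. Soon afterwards, F.\ Forstneri\v c and E.\ F.\ Wold \cite[Theorem 1.1]{FW} showed that such domains belong to a general pattern: in a Stein manifold with the density property, the inclusion of a closed complex submanifold $A$ of positive codimension can be approximated on compacts by Runge embeddings of its normal bundle. Let us say that $A$ \emph{has a Runge tube} if its normal bundle admits a holomorphic embedding onto a Runge domain which \emph{equals} the inclusion on the zero section. By \cite[Theorem 1.4]{FW}, every algebraic submanifold of $\C^n$ of codimension at least two has a Runge tube. In codimension one the question was left open even for the hyperbola
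\[
	H=\{(z,w)\in\C^2: zw=1\};
\]
see \cite[Problem 1.7]{FW}. The map $(z,t)\mapsto(z,(1+t)/z)$ does embed the normal bundle of $H$, but its image $\{z\ne0\}$ is not Runge.

In this paper we solve this problem, and we complete the theorem of Forstneri\v c and Wold for all connected algebraic curves other than embeddings of $\C^*$ in the plane.

\begin{theorem}\label{th:main}
\begin{itemize}
\item[\rm (a)] The hyperbola $H\subset\C^2$ has no Runge tube.
\item[\rm (b)] Let $A\subset\C^n$, $n\ge2$, be a smooth connected algebraic curve which is not isomorphic to $\C^*$. Then $A$ has a Runge tube if and only if $n\ge3$ or $A\cong\C$.
\end{itemize}
\end{theorem}

The case $n\ge3$ of (b) is \cite[Corollary 1.5]{FW}. For many plane curves, hyperbolicity of the complement already excludes tubes. The point of the theorem is that it covers curves such as $H$ and $\{z(z-1)w=1\}$, which have tubes but no Runge ones. For these curves the obstruction disappears when one variable is added.

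\begin{theorem}\label{th:positive}
For every entire function $p\not\equiv0$ on $\C^k$, the hypersurface
\[
	\{(z,w,x)\in\C^k\times\C\times\C: p(z)w=1\}
\]
has a Runge tube in $\C^{k+2}$. In particular, $H\times\C$ has a Runge tube in $\C^3$.
\end{theorem}

Recall that a complex manifold has the \emph{density property} of D.\ Varolin \cite{Var} if the complete holomorphic vector fields generate a dense Lie subalgebra of the algebra of all holomorphic vector fields. The same term is used for a Lie algebra of vector fields which is densely generated by its complete members. Forstneri\v c and Wold point out that their method stops at the question whether the fields vanishing on $H$ have the density property, and they compare it to the corresponding question for $(\C^*)^n$. It has been conjectured that all holomorphic automorphisms of $(\C^*)^n$ preserve the Haar form up to sign; see \cite[Sect.\ 2.1]{FK}. For flows of complete algebraic vector fields this was proved by E.\ Anders\'en \cite{And}.

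The following Schwarz lemma, on which Theorem \ref{th:main} rests, settles these questions in dimension two. We denote by $\B$ the unit ball of $\C^2$ and by $\D$ the unit disc.

\begin{theorem}\label{th:schwarz}
Let $(Y,\omega)$ be one of the pairs
\[
	\Bigl((\C^*)^2,\ \frac{dz\wedge dw}{zw}\Bigr),\qquad
	\Bigl(\C^2\setminus H,\ \frac{dz\wedge dw}{zw-1}\Bigr).
\]
If $F\colon\B\hra Y$ is a holomorphic embedding onto a Runge domain in $Y$ and $F^*\omega=g\,d\zeta_1\wedge d\zeta_2$, then $|g(0)|\le 14400\pi$.
\end{theorem}

\begin{corollary}\label{cor:density}
Let $(Y,\omega)$ be as in Theorem \ref{th:schwarz}.
\begin{itemize}
\item[\rm (a)] No Runge domain in $Y$ is biholomorphic to the total space of a holomorphic vector bundle of positive rank over a Stein manifold. In particular, none is biholomorphic to $\C^2$.
\item[\rm (b)] Every holomorphic automorphism $\phi$ of $Y$ satisfies $\phi^*\omega=\pm\omega$.
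\item[\rm (c)] $Y$ does not have the density property. Neither does the Lie algebra of holomorphic vector fields on $\C^2$ vanishing on $H$.
\end{itemize}
\end{corollary}

The torus $(\C^*)^2$ is an Oka manifold with the volume density property \cite{Var}. Hence, by (a), neither of these properties can replace the density property in \cite[Theorem 1.1]{FW}.

The idea of the proof is to use the Runge condition to choose a K\"ahler form on $Y$ which is Euclidean on a given ball and standard near infinity. The special Lagrangian tori of this form sweep out $Y$, up to one singular member. All of them have area $4\pi^2$, so the ball cannot be large.

Several ingredients come from elsewhere. The last step is M.\ Gromov's proof of the nonsqueezing theorem \cite{Gro}. The construction of the K\"ahler form follows J.\ Duval and N.\ Sibony \cite{DS}. The model fibration of $\C^2\setminus H$ is that of M.\ Gross \cite{Gross} and D.\ Auroux \cite{Aur}, and Lemma \ref{lem:flux} was suggested by the wall-crossing phenomenon studied in \cite{Aur,Lin}. T.\ Collins, A.\ Jacob and Y.-S.\ Lin \cite{CJL} extended special Lagrangian fibrations from infinity, for Tian--Yau metrics, by combining McLean's deformation theory with pseudoholomorphic curves. Lemma \ref{lem:curves} adapts their method to metrics which are not Ricci-flat. Some condition at infinity is needed here: H.\ Yuan \cite{Yuan} has recently found an exact K\"ahler form on $(\C^*)^2$ without a special Lagrangian fibration.

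Our arguments do not decide the following questions.

\begin{problem}
Does some algebraic embedding of $\C^*$ in $\C^2$, for instance the curve $\{z^2w=1\}$, have a Runge tube? Does Theorem \ref{th:schwarz} have an analogue for $(\C^*)^n$ with $n\ge3$? Does $(\C^*)^2$ contain a non-Runge domain biholomorphic to $\C^2$?
\end{problem}

\section{Proof of Theorem \ref{th:schwarz} and Corollary \ref{cor:density}}\label{sec:schwarz}

We first collect the standard facts that will be used. A Stein domain $\Omega$ in a Stein manifold $Y$ is Runge if and only if every compact $\Ocal(\Omega)$-convex set is $\Ocal(Y)$-convex. The preimage of a Stein Runge domain under a holomorphic map of Stein manifolds is Stein and Runge (see \cite{Hor}).

Let $J$ be an almost complex structure compatible with a symplectic form on a $4$-manifold. We need three theorems on closed connected $J$-holomorphic curves; see \cite[Sect.\ 2.6 and Appendix E]{MS} and \cite{Gro,Hum}.
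\begin{itemize}
\item Two simple curves with different images which meet have positive intersection number.
\item A simple curve $C$ of genus one with $C\cdot C=c_1(C)=0$ is embedded.
\item A sequence of tori of fixed area in a compact set has a subsequence converging to a stable curve of arithmetic genus one and the same area. The convergence holds in the Hausdorff sense and in the sense of currents.
\end{itemize}

Throughout the paper we write
\[
	f=zw-1,\quad M=\C^2\setminus H,\quad \omega=\frac{dz\wedge dw}{f}=\sigma+i\tau,\quad \eta=\operatorname{Im}\frac{df}{f},
\]
where $\sigma$ and $\tau$ are real, and $d^c=i(\bar\partial-\partial)$. The map $(z,f)$ identifies $M\setminus\{z=0\}$ with $(\C^*)^2$ and $\omega$ with the Haar form $dz\wedge df/(zf)$.

The Gysin sequence of $H\subset\C^2$ shows that $H_1(M;\Z)\cong\Z$, and that $H_2(M;\Z)\cong\Z$ is generated by the torus $\{|z|=1,\ |f|=1/2\}$. This torus can be displaced from itself, and the integral of $\omega$ over it is $\pm4\pi^2$. Hence \emph{the intersection form of $M$ vanishes, the periods of $\sigma$ lie in $4\pi^2\Z$, and $\tau$ is exact.}

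Consider the strongly plurisubharmonic exhaustion function
\[
	\rho_0=|z|^2+|w|^2+|f|^{-2}
\]
on $M$. We call a smooth strongly plurisubharmonic function $\rho$ on $M$ \emph{admissible} if $\rho=c\rho_0-c'$ outside a compact set, for some constants $c>0$ and $c'$. We call a compact set $K\subset M$ \emph{meromorphically convex} if for every $x\in M\setminus K$ there is $h\in\Ocal(M)$ which vanishes at $x$ and has no zeros on $K$.

\begin{lemma}\label{lem:potential}
Let $\psi$ be a smooth strongly plurisubharmonic function near a compact set $K\subset M$. If $K$ is meromorphically convex, there is an admissible function $\rho$ with $dd^c\rho=dd^c\psi$ near $K$. If $K$ is $\Ocal(M)$-convex, there is one with $\rho=\psi$ near $K$.
\end{lemma}

\begin{proof}
Let $\widetilde\max$ be a regularized maximum which equals the maximum when the arguments differ by at least $1$. Pick a smooth function $\chi$ with compact support in the domain of $\psi$ which equals $1$ on an open set $W\supset K$. Choose $c_0>\max_K\rho_0$ and set $L=\{\rho_0\le c_0+2\}\setminus W$.

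Given $x\in L$, take $h\in\Ocal(M)$ with $h(x)=0$ and $\log|h|>\rho_0+1$ on $K$. Then $\varphi_x=\widetilde\max(\log|h|,\rho_0)$ is smooth and plurisubharmonic on $M$, strongly so near $x$, and pluriharmonic near $K$. If $K$ is $\Ocal(M)$-convex, we instead take $h$ such that $\operatorname{Re}h+\rho_0$ is less than $-1$ on $K$ and greater than $1$ at $x$. We then put $\varphi_x=\widetilde\max(0,\operatorname{Re}h+\rho_0)$, which vanishes near $K$.

A finite sum $\varphi$ of these functions is strongly plurisubharmonic on $L$. For large $N$, the function $\rho_1=\chi\psi+N\varphi$ is therefore strongly plurisubharmonic on $\{\rho_0\le c_0+2\}$. On this set define
\[
	\rho=\widetilde\max\bigl(\rho_1,\ c(\rho_0-c_0-1)\bigr).
\]
If $c$ is large, then $\rho=\rho_1$ near $K$ and $\rho=c(\rho_0-c_0-1)$ near $\{\rho_0=c_0+2\}$. We extend $\rho$ to $M$ by the latter formula.
\end{proof}

Fix an admissible function $\rho$ and put $\kappa=dd^c\rho$. Let $\lambda>0$ be the smooth function with $(\lambda\kappa)^2=\tau^2$. On each tangent space there are complex linear coordinates $\xi_j=x_j+iy_j$ in which
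\begin{equation}\label{eq:normal}
	\omega=d\xi_1\wedge d\xi_2,\qquad \lambda\kappa=dx_1\wedge dy_1+dx_2\wedge dy_2 .
\end{equation}
Define the almost complex structure $J$ by requiring that $\sigma(\cdot,J\cdot)$ be the Hermitian metric with fundamental form $\lambda\kappa$. Thus $J$ is compatible with the symplectic form $\sigma$. In the coordinates \eqref{eq:normal}, the functions $x_1+ix_2$ and $y_1-iy_2$ are $J$-linear, and
\[
	d(x_1+ix_2)\wedge d(y_1-iy_2)=\lambda\kappa-i\tau .
\]
So $\lambda\kappa-i\tau$ is a nowhere vanishing $(2,0)$-form for $J$. It follows that $c_1(TM,J)=0$, that
\begin{equation}\label{eq:rotate}
	\tau(v,v')=\lambda\kappa(v,Jv')
\end{equation}
for all tangent vectors $v,v'$, and that \emph{a real $2$-plane is $J$-invariant if and only if $\kappa$ and $\tau$ vanish on it}. In other words, the $J$-holomorphic curves are the special Lagrangian surfaces (cf.\ \cite{HL}). We orient them by $\sigma$, and their area is the integral of $\sigma$.

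Near infinity such curves can be written down. Let $V$ be the real vector field generating the circle action $(z,w)\mapsto(e^{is}z,e^{-is}w)$, and put $\mu=|z|^2-|w|^2$. We have $\iota_V\omega=i\,df/f$ and $d^c\rho_0(V)=2\mu$, whence
\begin{equation}\label{eq:moment}
	\iota_V\sigma=-\eta,\qquad \iota_V\tau=d\log|f|,\qquad \iota_V dd^c\rho_0=-2\,d\mu .
\end{equation}
The map $\Pi=(\mu,\log|f|)\colon M\to\R^2$ is proper. Every nontrivial real linear combination of $dd^c\rho_0$ and $\tau$ is nondegenerate, so $\Pi$ is a submersion away from the origin of $\C^2$, the only zero of $V$. For $b\ne0$, the fibre $T_b=\Pi^{-1}(b)$ is a torus, fibred by the orbits of $V$ over a circle $|f|=\mathrm{const}$. By \eqref{eq:moment}, the forms $\tau$ and $dd^c\rho_0$ vanish on $T_b$, and $\int_{T_b}\sigma=4\pi^2$. Since $\rho$ is admissible, there is $b_0>0$ such that $\rho=c\rho_0-c'$ near $\{|\Pi|\ge b_0\}$. The tori $T_b$ with $|b|\ge b_0$ are thus $J$-holomorphic.

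Let $\Tcal$ be the set of embedded $J$-holomorphic tori of area $4\pi^2$ in $M$. Let $\Sigma$ be the union of the images of all $J$-holomorphic spheres of area $4\pi^2$.

\begin{lemma}\label{lem:curves}
The set $\Sigma$ is empty or is the image of a single sphere. The members of $\Tcal$ are the fibres of a locally trivial topological torus bundle $M\setminus\Sigma\to\Tcal$ over a connected Hausdorff surface. In particular, every point of $M$ lies on a closed $J$-holomorphic curve of area $4\pi^2$.
\end{lemma}

\begin{proof}
In this proof, a \emph{curve} is the image of a $J$-holomorphic sphere or torus of area $4\pi^2$. The area of any nonconstant closed $J$-holomorphic map is a positive multiple of $4\pi^2$, so every curve is simply parametrized. Since the intersection form and $c_1$ vanish, distinct curves are disjoint, and those of genus one are embedded. In particular, a curve either is one of the tori $T_b$ with $|b|\ge b_0$, or it lies in the compact set $\{|\Pi|\le b_0\}$.

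\smallskip\noindent\emph{Step 1: There is at most one sphere.}
Let $Q=\{zw-s^2=1\}\subset\C^3$. The complement $\widehat M$ of the conic $\{s=0\}\cong\C^*$ in $Q$ is an unbranched double cover of $M$. The quadric $Q$ is diffeomorphic to $T^*S^2$, so $H_2(Q;\Z)\cong\Z$ with nonzero intersection form. By the Gysin sequence, the kernel of $H_2(\widehat M;\Z)\to H_2(Q;\Z)$ is generated by the torus $\{|z|=1,\ |s|=1/2\}$. The integral of $\omega=2\,dz\wedge ds/(zs)$ over this torus is $\pm8\pi^2$.

A sphere of area $4\pi^2$ in $M$ lifts to $\widehat M$, and the lift therefore has a nonzero class in $H_2(Q;\Z)$. Any two such lifts have nonzero intersection number. Hence the two spheres meet in $M$, so they coincide.

\smallskip\noindent\emph{Step 2: Compactness.}
Let $C_k\in\Tcal$ and $x_k\in C_k$, with $x_k\to x\in M$. The tori $C_k$ lie in a fixed compact set, so a subsequence converges to a stable curve of arithmetic genus one and area $4\pi^2$. The limit has exactly one nonconstant component, because each such component has area at least $4\pi^2$. Thus the subsequence converges to a curve passing through $x$.

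\smallskip\noindent\emph{Step 3: Deformations.}
The first part of this step is McLean's theorem \cite{McL}, in the form given in \cite[Proposition 2.5]{Aur}. Let $C\in\Tcal$. To a small normal vector field $v$ of class $\mathcal C^{1,1/2}$ along $C$ we associate the pullbacks of $\kappa$ and $\tau$ by $\exp v\colon C\to M$. These are two $2$-forms of class $\mathcal C^{0,1/2}$ with integral zero. They both vanish precisely when the graph of $v$ is $J$-holomorphic, and in that case $v$ is smooth by elliptic regularity.

Since $C$ is Lagrangian for $\kappa$, the map $v\mapsto\alpha=\iota_v\kappa|_C$ identifies normal fields with $1$-forms on $C$. By \eqref{eq:rotate} we have $\iota_v\tau|_C=\lambda\,\alpha\circ J$. The linearized operator is therefore
\begin{equation}\label{eq:linear}
	\alpha\longmapsto\bigl(d\alpha,\ d(\lambda\,\alpha\circ J)\bigr).
\end{equation}
The scalar operator $h\mapsto d(\lambda\,dh\circ J)$ is elliptic and self-adjoint, and its kernel consists of the constants. Consequently \eqref{eq:linear} is onto the pairs of forms with integral zero, and its kernel is isomorphic to $H^1(C;\R)\cong\R^2$. By the implicit function theorem, the small solutions $v$ form a family parametrized by a disc $\Delta\subset\R^2$, whose tangent space at $v=0$ is this kernel.

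Different solutions give different members of $\Tcal$, and these are disjoint. So the evaluation map $\Delta\times C\to M$ is injective. By invariance of domain, it is a homeomorphism onto an open neighborhood of $C$.

\smallskip\noindent\emph{Step 4: Conclusion.}
The union $U$ of the members of $\Tcal$ is nonempty and disjoint from $\Sigma$. It is open by Step 3 and closed in $M\setminus\Sigma$ by Step 2. By Step 1, $\Sigma$ is empty or is a smooth image of $S^2$, so $M\setminus\Sigma$ is connected. Hence $U=M\setminus\Sigma$. Step 3 provides charts on $\Tcal$ and local trivializations. It also shows that each torus has arbitrarily small neighborhoods which are unions of tori, so $\Tcal$ is Hausdorff.
\end{proof}

We can now bound the size of a ball on which $\omega$ is standard.

\begin{lemma}\label{lem:ball}
Let $K\subset M$ be a compact meromorphically convex set. Suppose that $\xi=(\xi_1,\xi_2)$ is an injective holomorphic map near $K$ such that $\omega=d\xi_1\wedge d\xi_2$ and $\xi(K)$ is the closed ball of radius $R$ centered at $0$. Then $R^2\le4\pi$.
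\end{lemma}

\begin{proof}
Lemma \ref{lem:potential} gives an admissible $\rho$ with $dd^c\rho=dd^c|\xi|^2$ near $K$. Then \eqref{eq:normal} holds throughout $K$ in the coordinates $\xi$. So on $K$ the structure $J$ is constant and orthogonal, and $\sigma$ is its Euclidean K\"ahler form. By Lemma \ref{lem:curves}, a closed $J$-holomorphic curve of area $4\pi^2$ passes through $\xi^{-1}(0)$. Its intersection with the open ball is a closed complex curve in this ball, for the complex structure $J$, which contains the center. By Lelong's inequality it has area at least $\pi R^2$. Hence $\pi R^2\le4\pi^2$.
\end{proof}

The next lemma contains Theorem \ref{th:schwarz}. The additional generality will be needed for Theorem \ref{th:main}\,(b).

\begin{lemma}\label{lem:schwarz}
Let $Y$ be a Stein surface with a holomorphic $2$-form $\omega_Y$, and let $Y'=\{\omega_Y\ne0\}$. Assume that for some polynomial $P$ there is a biholomorphism $j\colon Y'\to M\setminus\{P=0\}$ with $j^*\omega=\omega_Y$. If $F\colon\B\hra Y$ is a holomorphic embedding with Runge image and $F^*\omega_Y=g\,d\zeta_1\wedge d\zeta_2$, then $|g(0)|\le14400\pi$.
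\end{lemma}

\begin{proof}
We first note that if $K\subset Y'$ is compact and $\Ocal(Y)$-convex, then $j(K)$ is meromorphically convex in $M$. Indeed, let $x\in M\setminus j(K)$. If $P(x)=0$, the function $P$ will do. Otherwise we use that $j(K)$ is holomorphically convex in the affine manifold $M\setminus\{P=0\}$, on which regular functions are dense among holomorphic ones. This gives $h\in\Ocal(M)$ and $N\ge0$ such that $h/P^N$ equals $1$ at $x$ and has modulus less than $1$ on $j(K)$. Then $h-P^N$ vanishes at $x$ and nowhere on $j(K)$.

We now use the rescaling argument from the classical proof of Bloch's theorem. Replacing $F(\zeta)$ by $F(t\zeta)$ and letting $t\nearrow1$, we may assume that $g$ is holomorphic on $\overline\B$. We may also assume $g(0)\ne0$. Let $a\in\B$ maximize $(1-|\zeta|)^2|g(\zeta)|$, and put $\delta=1-|a|$. Then $|g(0)|\le\delta^2|g(a)|$, and $|g(\zeta)|\le4|g(a)|$ for $|\zeta-a|\le\delta/2$. For such $\zeta$, the ordinary Schwarz lemma gives
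\[
	|g(\zeta)/g(a)-1|\le10|\zeta-a|/\delta .
\]
Hence $|g/g(a)-1|<1/2$ on the closed bidisc $\overline\Delta$ with center $a$ and radii $r=\delta/30$. In particular, $F(\overline\Delta)\subset Y'$. Choose $\gamma$ with $\gamma^2=g(a)$, and define on $\overline\Delta$
\[
	\xi_1=\frac1\gamma\int_{a_1}^{\zeta_1}g(t,\zeta_2)\,dt,\qquad \xi_2=\gamma(\zeta_2-a_2).
\]
Then $d\xi_1\wedge d\xi_2=F^*\omega_Y$ and
\[
	|\xi_1(\zeta_1,\zeta_2)-\xi_1(\zeta_1',\zeta_2)|\ge\tfrac12|\gamma|\,|\zeta_1-\zeta_1'| .
\]
So $\xi$ is injective, $\xi(a)=0$, and $|\xi|\ge|\gamma|r/2$ on the boundary of $\Delta$.

For $R<|\gamma|r/2$, the set $K_0=\{\zeta\in\Delta:|\xi(\zeta)|\le R\}$ is therefore compact, and $\xi$ maps it onto the closed ball of radius $R$. It is $\Ocal(\Delta)$-convex and hence $\Ocal(\B)$-convex. Thus $F(K_0)$ is $\Ocal(Y)$-convex, and Lemma \ref{lem:ball} applies to $j(F(K_0))$. Letting $R\nearrow|\gamma|r/2$ we obtain $|g(a)|r^2\le16\pi$. Hence $|g(0)|\le\delta^2|g(a)|\le900\cdot16\pi$.
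\end{proof}

\noindent{\em Proof of Theorem \ref{th:schwarz}.}
Apply Lemma \ref{lem:schwarz} with $P=1$ if $Y=M$, and with $P=z$ if $Y=(\C^*)^2\cong M\setminus\{z=0\}$.
\qed

\smallskip
\noindent{\em Proof of Corollary \ref{cor:density}.}
(a) A two-dimensional total space of this kind contains a Runge copy of $\D\times\C$. Indeed, it is either $\C^2$ or a line bundle over an open Riemann surface, and in the latter case we restrict the bundle to a small disc. So we would get a Runge embedding $\Phi\colon\D\times\C\hra Y$. The maps $\zeta\mapsto\Phi(\zeta_1,N\zeta_2)$ then contradict Theorem \ref{th:schwarz} for large $N$.

(b) Regard $(\C^*)^2$ as a dense subset of $Y$, using the coordinates $(z,f)$ if $Y=M$. For $a\in(\C^*)^2$, define $F_a\colon\B\hra Y$ by $F_a(\zeta)=(a_1e^{\zeta_1},a_2e^{\zeta_2})$. The set $a_1\exp(\D)\times a_2\exp(\D)$ is a product of simply connected domains, so it is Runge in $\C^2$. Since the coordinates are holomorphic on all of $Y$, this set is Runge in $Y$, and hence so is $F_a(\B)$.

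Write $\phi^*\omega=G\omega$. Theorem \ref{th:schwarz}, applied to $\phi\circ F_a$, gives $|G(a)|\le14400\pi$ for every $a\in(\C^*)^2$. By Liouville's theorem, $G$ is constant. Finally, $\phi$ acts by $\pm1$ on $H_2(Y;\Z)\cong\Z$, and $\omega$ has a nonzero period. Hence $G=\pm1$.

(c) By (b), every complete holomorphic vector field on $Y$ has divergence zero with respect to $\omega$. So does every field in the closed Lie algebra which they generate. However, $z^2\partial_z$ has divergence $z$ on $(\C^*)^2$, and $fz\,\partial_z$ has divergence $f$ on $M$. The field $fz\,\partial_z$ vanishes on $H$, and a complete field on $\C^2$ vanishing on $H$ is complete on $M$. This gives the last claim.
\qed

\section{Proof of Theorems \ref{th:main} and \ref{th:positive}}\label{sec:tubes}

The normal bundle of an affine plane curve $A$ is trivial, so a Runge tube around $A$ is an embedding $\Phi\colon A\times\C\hra\C^2$. We first show that around the graph of a rational function, such an embedding must preserve certain volume forms.

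Let $p,q\in\C[z]$ be coprime, and put $f_A=p(z)w-q(z)$ and $A=\{f_A=0\}$. We identify $A$ with $\{x\in\C:p(x)\ne0\}$ by the first projection. To each zero $a$ of $p$ we associate the form
\[
	\omega_a=\frac{dz}{z-a}\wedge\frac{df_A}{f_A}=\frac{p_a(z)\,dz\wedge dw}{f_A},
	\qquad\text{where } p_a(z)=\frac{p(z)}{z-a}.
\]
It is holomorphic on $\C^2\setminus A$.

\begin{lemma}\label{lem:rigid}
If $\Phi\colon A\times\C\hra\C^2$ is a Runge tube around $A$, then for every zero $a$ of $p$ we have
\[
	\Phi^*\omega_a=\frac{dx}{x-a}\wedge\frac{dt}{t},\qquad (x,t)\in A\times\C^*.
\]
\end{lemma}

\begin{proof}
Since $f_A(a,w)=-q(a)\ne0$, the map
\[
	j(z,w)=\Bigl(z-a,\ \frac{1+f_A(z,w)/q(a)}{z-a}\Bigr)
\]
is polynomial. Its second component equals $p_a(z)w/q(a)$ plus a polynomial in $z$. Moreover, $f\circ j=f_A/q(a)$ and $j^*\omega=\omega_a$. Thus $j$ maps the subset $\{\omega_a\ne0\}=\{p_a\ne0\}$ of $\C^2\setminus A$ biholomorphically onto $M\setminus\{p_a(z+a)=0\}$. So Lemma \ref{lem:schwarz} applies to $(\C^2\setminus A,\omega_a)$.

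As $\Phi$ is injective, $\Phi^{-1}(A)=A\times\{0\}$. Hence $f_A\circ\Phi=tu$, where $u\in\Ocal(A\times\C)$ has no zeros. It follows that $\Phi^*\omega_a=G\,dx\wedge dt/t$ with $G\in\Ocal(A\times\C)$ and $G(x,0)=1/(x-a)$.

Fix $x\in A$ and $r>0$ with $x+r\D\subset A$. For every $t\in\C^*$, the map
\[
	\B\ni\zeta\longmapsto\Phi\bigl(x+r\zeta_1,\ t(1+\zeta_2/2)\bigr)
\]
is an embedding into $\C^2\setminus A$. Its image is Runge in $\C^2$, and hence in $\C^2\setminus A$. By Lemma \ref{lem:schwarz}, $r|G(x,t)|/2\le14400\pi$. So the entire function $G(x,\cdot)$ is constant.
\end{proof}

For the hyperbola we need a second obstruction. Fix a real $1$-form $\nu$ on $M$ with $d\nu=\tau$. For an admissible function $\rho$ and a closed $J$-holomorphic curve $C$, put
\[
	Z(C)=\bigl(Z_1(C),Z_2(C)\bigr)=\Bigl(\int_C\eta\wedge d^c\rho,\ \int_C\eta\wedge\nu\Bigr)\in\R^2 .
\]
Note that the integrand of $Z_2$ does not depend on $\rho$. If a closed surface $C$ on which $\tau$ vanishes is moved with velocity $v$, then Cartan's formula gives the first variation
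\begin{equation}\label{eq:variation}
	\dot Z_2=\int_C\eta\wedge\iota_v\tau .
\end{equation}
In the same way, $\dot Z_1=\int_C\eta\wedge\iota_v\kappa$ if $\kappa$ vanishes on $C$.

\begin{lemma}\label{lem:flux}
For every admissible function $\rho$ and every $C\in\Tcal$ we have $Z(C)\ne0$.
\end{lemma}

\begin{proof}
If $\beta$ is a $1$-form on $T_b$ with $\beta(V)$ constant, then $\int_{T_b}\eta\wedge\beta=4\pi^2\beta(V)$. Together with \eqref{eq:moment} and \eqref{eq:variation}, this gives
\begin{equation}\label{eq:affine}
	Z(T_b)=\bigl(8\pi^2c\,b_1,\ -4\pi^2b_2+\mathrm{const}\bigr),\qquad b=(b_1,b_2),\quad |b|\ge b_0 .
\end{equation}
The pullbacks of $\eta$, $d^c\rho$ and $\nu$ to a $J$-holomorphic sphere are closed, hence exact. So $Z(\Sigma)=0$ if $\Sigma\ne\varnothing$.

We claim that $Z\colon\Tcal\to\R^2$ is a local homeomorphism. The form $\eta$ is not exact on $T_b$. Since $\Tcal$ is connected, it is not exact on any $C\in\Tcal$. The differential of $Z$ at $C$ sends an element $\alpha$ of the kernel of \eqref{eq:linear} to
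\[
	\Bigl(\int_C\eta\wedge\alpha,\ \int_C\eta\wedge(\lambda\,\alpha\circ J)\Bigr).
\]
Suppose that both integrals vanish. Since $H^1(C;\R)$ has dimension two, the classes of the closed forms $\alpha$ and $\lambda\,\alpha\circ J$ are then multiples of $[\eta]$. Thus $\int_C\lambda\,\alpha\wedge(\alpha\circ J)=0$, which forces $\alpha=0$. This proves the claim.

Next, $Z$ is proper over $\R^2\setminus\{0\}$. Indeed, let $Z(C_k)\to y\ne0$. By \eqref{eq:affine}, the tori $C_k$ lie in a compact set. By Step 2 in the proof of Lemma \ref{lem:curves}, a subsequence converges to a curve $C$ with $Z(C)=y$. This curve is not $\Sigma$, so $C\in\Tcal$, and the subsequence converges in $\Tcal$.

Hence $Z$ is a covering over $\R^2\setminus\{0\}$. By compactness, $Z$ is bounded on the tori contained in $\{|\Pi|\le b_0\}$. So \eqref{eq:affine} shows that distant points have exactly one preimage, and the covering has one sheet.

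Assume now that $Z$ takes the value $0$ on $\Tcal$. Then $Z$ is onto. It is also injective, being a local homeomorphism on a Hausdorff space which is injective on a dense open subset. So $Z\colon\Tcal\to\R^2$ is a homeomorphism, and the tori with $|Z|\le1$ fill a compact subset of $M\setminus\Sigma$.

If $\Sigma\ne\varnothing$, take tori $C_k$ through points tending to a point of $\Sigma$. A subsequence converges to $\Sigma$, so $Z(C_k)\to0$ along it, which contradicts the previous sentence. Hence $\Sigma=\varnothing$, and $M$ is a torus bundle over $\R^2$. This is impossible, since $H_1(M;\Z)\cong\Z$.
\end{proof}

\noindent{\em Proof of Theorem \ref{th:main}\,{\rm (a)}.}
Suppose that $\Phi\colon\C^*\times\C\hra\C^2$ is a Runge tube around $H$. Lemma \ref{lem:rigid}, with $p(z)=z$ and $q=1$, gives $\Phi^*\omega=dx\wedge dt/(xt)$. Hence $\tau$ vanishes on the tori
\[
	C_r=\Phi(\{|x|=1,\ |t|=r\})\subset M,\qquad r>0,
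\]
and $\sigma$ restricts to an area form of total mass $4\pi^2$ on each of them.

Write $f\circ\Phi=tu$, where $u$ has no zeros on $\C^*\times\C$. Then $\Phi^*\eta$ is cohomologous to $d\arg t+m\,d\arg x$ for some $m\in\Z$. If $v$ is the velocity of $C_r$ with respect to the parameter $\log r$, then $\Phi^*(\iota_v\tau)=-d\arg x$. By \eqref{eq:variation}, $\int_{C_r}\eta\wedge\nu$ is an affine function of $\log r$ with slope $\pm4\pi^2$. We fix the value of $r$ for which this integral vanishes.

The torus $C_r$ is $\Ocal(M)$-convex. Indeed, the set $L=\Phi(\{|x|=1,\ |t|\le r\})$ is polynomially convex because the tube is Runge. So the $\Ocal(M)$-hull of $C_r$ lies in $L\setminus H$. Approximating $u\circ\Phi^{-1}$ on $L$ by polynomials, we see that $1/t$ is a uniform limit of functions in $\Ocal(M)$ on compact subsets of $L\setminus H$. This excludes the points with $|t|<r$ from the hull.

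By Lemma \ref{lem:potential}, there is an admissible function $\rho$ such that
\[
	\rho\circ\Phi=(\log|x|)^2+(\log|t/r|)^2\qquad\text{near }\{|x|=1,\ |t|=r\}.
\]
Then $d^c\rho=0$ at every point of $C_r$, so $\kappa$ vanishes on $C_r$. Thus $C_r\in\Tcal$ and $Z(C_r)=0$, contradicting Lemma \ref{lem:flux}.
\qed

\smallskip
For part (b) we use three theorems from the theory of open surfaces. In the first two, $Y$ is a smooth affine surface and $\bar\kappa(Y)$ is its logarithmic Kodaira dimension.
\begin{itemize}
\item[(i)] If $\bar\kappa(Y)=2$, then every holomorphic map $\D\times\C\to Y$ has rank at most one (Sakai \cite{Sak74,Sak77}; see also \cite[Chapter 7]{Kob}).
\item[(ii)] If $\bar\kappa(Y)=1$, then there is a morphism from $Y$ onto a smooth curve with general fibre $\C^*$ (Kawamata \cite{Kaw}; see also \cite{Miy}).
\item[(iii)] A closed algebraic curve in $\C^2$ isomorphic to $\C$ is mapped onto $\{z=0\}$ by a polynomial automorphism (Abhyankar and Moh \cite{AM}, Suzuki \cite{Suz}).
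\end{itemize}

\noindent{\em Proof of Theorem \ref{th:main}\,{\rm (b)}.}
For $n\ge3$ a Runge tube exists by \cite[Corollary 1.5]{FW}. For $n=2$ and $A\cong\C$, it exists by (iii). Assume now that $A\subset\C^2$ is isomorphic to neither $\C$ nor $\C^*$, and that $\Phi$ is a Runge tube around $A$. Then $A$ has positive genus, or it is rational with $k\ge3$ punctures. The surface $Y=\C^2\setminus A$ contains a copy of $\D\times\C^*$, so $\bar\kappa(Y)\le1$ by (i).

Blow up $\PP^2$ over the line at infinity to obtain a compactification $S$ of $\C^2$ such that $D=D_\infty+\bar A$ has simple normal crossings. Here $D_\infty=S\setminus\C^2$, and $\bar A$ is the closure of $A$. The divisor $D_\infty$ is connected and big, and $H^1(S,K_S)=0$.

If $\bar A$ has positive genus, the residue sequence shows that $K_S+\bar A$ has a nonzero section. Then $K_S+D$ is big, that is, $\bar\kappa(Y)=2$, which is excluded. So $A$ is rational and $k\ge3$. Since $D_\infty$ is reduced and connected and $H^1(S,\Ocal_S)=0$, the group $H^1(S,K_S+D_\infty)\cong H^1(S,-D_\infty)^*$ vanishes. Therefore the residue map
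\[
	H^0(S,K_S+D)\longrightarrow H^0(\bar A,K_{\bar A}+D_\infty|_{\bar A})\cong\C^{k-1}
\]
is onto. We obtain two logarithmic forms $\omega',\omega''$ whose quotient is nonconstant on $A$. In particular, $\bar\kappa(Y)=1$.

We now blow up further at points of $D$, replacing $D$ by its reduced total transform and $\bar A$ by its strict transform. The forms $\omega',\omega''$ remain logarithmic. We may thus assume that the fibration in (ii) extends to a morphism $\pi\colon S\to\PP^1$ whose general fibre $\Gamma\cong\PP^1$ meets $D$ transversally in two points. Then $(K_S+D)\cdot\Gamma=0$. So the zero divisors of $\omega'$ and $\omega''$, as sections of $K_S+D$, lie in fibres, and $\omega'/\omega''$ is a rational function of $\pi$. It follows that $\pi$ is nonconstant on $\bar A$, so one of the two points of $\Gamma\cap D$ lies on $\bar A$. The other one lies over the line at infinity, since $\C^2$ contains no compact curves.

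Consequently, the general fibres of $\pi$ give pairwise disjoint closed curves in $\C^2$. Each is isomorphic to $\C$ and meets $A$ transversally in a single point. By (iii), we may assume that one of them is $\{z=0\}$. On each of the others, $z$ is a polynomial without zeros, so these curves are vertical lines as well. Hence the irreducible equation of $A$ has degree one in $w$. That is, $A=\{p(z)w=q(z)\}$ with $p$ and $q$ coprime. As $k\ge3$, the polynomial $p$ has two distinct zeros $a$ and $b$.

Apply Lemma \ref{lem:rigid} to $\omega_a$ and $\omega_b$, and take the quotient. This gives
\[
	\frac{z\circ\Phi-b}{z\circ\Phi-a}=\frac{x-b}{x-a},
\]
so $z\circ\Phi=x$. Thus $\Phi(x,\cdot)$ is an injective holomorphic map of $\C$ into the line $\{z=x\}$, and hence it is onto this line. The image of $\Phi$ is therefore $\{p(z)\ne0\}$. This domain is not Runge, since by the maximum principle $1/p$ cannot be approximated on it by entire functions. This contradiction completes the proof.
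\qed

\smallskip
\noindent{\em Proof of Theorem \ref{th:positive}.}
Consider the automorphism
\[
	G(u,v)=\Bigl(\frac{u+v}2,\ 2^{(u+v)/2-1}\,v\Bigr)
\]
of $\C^2$. It fixes the points $(0,0)$ and $(1,1)$, and both eigenvalues of $L=DG(0)$ equal $1/2$. The basin of attraction $\Omega$ of the origin is a Stein Runge domain, being an increasing union of images of a ball under automorphisms. It does not contain $(1,1)$. Since $(1/2)^2<1/2$, the maps $L^{-m}\circ G^m$ converge to a biholomorphism $\Psi\colon\Omega\to\C^2$ by Rosay and Rudin \cite[Theorem 9.1]{RR}. On the line $\{v=0\}$ we have $G(u,0)=L(u,0)=(u/2,0)$. So this line lies in $\Omega$, and $\Psi$ fixes it pointwise.

Define $\Theta\colon\C^{k+2}\to\C^2$ by
\[
	\Theta(z,w,x)=\bigl(1+p(z)x,\ 1-p(z)w\bigr).
\]
The preimage $\Theta^{-1}(\Omega)$ is Runge in $\C^{k+2}$. It misses $\{p=0\}$, because $\Theta=(1,1)$ there. If $p(z)\ne0$, then $\Theta(z,\cdot,\cdot)$ is an affine automorphism of $\C^2$. Hence $(z,\Psi\circ\Theta)$ maps $\Theta^{-1}(\Omega)$ biholomorphically onto $\{p\ne0\}\times\C^2$, and it maps the hypersurface $A=\{p(z)w=1\}$ onto $\{p\ne0\}\times\C\times\{0\}$. This identifies $\Theta^{-1}(\Omega)$ with the total space $A\times\C$ of the trivial normal bundle, and $A$ with its zero section.
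\qed

\end{document}
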